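\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{openproblem}[remark]{Open Problem}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\ALG}{ALG}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ROM}{\rho_{\mathrm{ROM}}}

\title{On the Memory and the Input Order of\\ Conceptually Simple Matching Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two results about the resources used by greedy-like algorithms for maximum matching.

The first, which is our main result, concerns memory. With one bit per vertex, the greedy algorithm determines the size of a maximum matching up to a factor of two in one pass. It has been a long-standing question in graph streaming whether any constant factor can be achieved in sublinear space when the order of the stream is adversarial. We show that it can, and with essentially the ratio of greedy. For every fixed $\epsilon>0$ we give a randomized one-pass algorithm that estimates the maximum matching size of an arbitrary $n$-vertex graph with ratio $1/2-\epsilon$ using $O(n(\log\log n)^3/\log n)$ bits.

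The second result concerns the order of the input. Borodin, Pankratov and Salehi-Abari asked whether a well-chosen priority order on the online vertices of a bipartite graph can outperform a uniformly random order. We show that no order fixed in advance can. The best ratio of a fully randomized fixed priority algorithm is exactly the best ratio in the random order model, and with a deterministic order it is exactly $1-1/e$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The \textsc{Greedy} algorithm scans the edges of a graph and takes an edge whenever both of its endpoints are unmatched. It finds at least half of a maximum matching, and all it has to remember is which vertices are matched. Borodin, Pankratov and Salehi-Abari~\cite{BPS} asked how far such \emph{conceptually simple} algorithms can be pushed by additional passes, by stochastic inputs, and by the freedom to sort the input. Much has been learned since then about the first two directions. We take up the third direction, together with a more basic question about the memory that \textsc{Greedy} uses. We first review the relevant models and then state our results.

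\paragraph{Online Models.} In online bipartite matching the vertices of one side arrive with their neighborhoods and must be matched irrevocably. Under an adversarial order the \textsc{Ranking} algorithm of Karp, Vazirani and Vazirani~\cite{KVV} has the optimal ratio $1-1/e$. In the random order model (ROM), its ratio lies between $0.696$~\cite{MY} and $0.727$~\cite{KMT}. No algorithm can beat $1-e^{1-e}\approx0.8206$ in the ROM model or in the known IID model~\cite{CGPV}. D\"utting, Feldman and Molina~\cite{DFM} recently attained this bound in the latter.

\paragraph{Semi-streaming Model.} A semi-streaming algorithm~\cite{FKMSZ} has $n\cdot\mathrm{polylog}(n)$ bits of memory. In this space $O(1/\epsilon^2)$ passes suffice to find a $(1-\epsilon)$-approximate matching~\cite{ALT,Terao}. In one pass over the edges, Assadi, Jiang and Xiang~\cite{AJX} proved that the ratio $1/2$ of \textsc{Greedy} cannot be improved. The multi-pass algorithm of~\cite{BPS} is notable for needing only $O(n)$ bits for a constant number of passes.

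\paragraph{Streaming in Sublinear Space.} With $o(n)$ bits one cannot store a large matching, but one can still hope to estimate its size. Deterministic algorithms cannot do this within a constant factor~\cite{CK}. Randomized algorithms can do it on graphs of bounded arboricity~\cite{EHLMO,MV}. If the edges arrive in random order, a polylogarithmic factor can be achieved in polylogarithmic space~\cite{KKS,KMNT}. For general graphs in adversarial order, the best tradeoff that we know of is the $\alpha$-approximation in space $\widetilde O(n/\alpha^2)$ of Assadi, Khanna and Li~\cite{AKL}. For constant $\alpha$ this does not improve on the $n$ bits of \textsc{Greedy}. To our knowledge, it has remained open whether any constant factor is possible in one pass with $o(n)$ bits, even for bipartite graphs.

\paragraph{Priority Model.} A priority algorithm~\cite{BNR} chooses an order on all possible input items and then processes the actual items online in that order. The order is either \emph{fixed} at the start or revised \emph{adaptively}. Pena and Borodin~\cite{PB} showed that deterministic priority algorithms for bipartite matching cannot beat $1/2$, and that fully randomized ones cannot beat $53/54$. Besser and Poloczek~\cite{BP}, and later~\cite{BPS}, showed that natural algorithms that put low-degree vertices first do worse than \textsc{Ranking} under a random order. The authors of~\cite{BPS} asked whether some other order does better, and what the best ratio of a randomized priority algorithm is.

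\subsection{Summary of Our Results}

\paragraph{Our Result for Sublinear Space.} We estimate the maximum matching size with ratio $1/2-\epsilon$ in one pass and $O(n(\log\log n)^3/\log n)$ bits (Theorem~\ref{thm:stream}). The graph need not be bipartite, and the edges may arrive in any order. In particular, the result covers bipartite graphs whose online vertices arrive one at a time. The saving over \textsc{Greedy} is only a nearly logarithmic factor, and we do not obtain space $n^{1-\Omega(1)}$.

The algorithm runs \textsc{Greedy} on a random set of about $n/\log n$ vertices. This run implicitly marks a set of vertices in the whole graph. The marked set carries a large fractional matching, and after its removal and a small cleanup the maximum degree is below $\log^2n$. We cannot store the marked set, but we can decide membership in it for sampled vertices. On a graph of maximum degree $\Delta$, a weighted count of closed walks of length $O(\sqrt\Delta)$ determines the matching size up to a factor of about two. For our $\Delta$ these walks are just short enough to be counted from a vertex sample. The losses of the two steps do not multiply, so the final ratio is still $1/2-\epsilon$.

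The ingredients have precedents. Running a greedy algorithm on a vertex sample in order to reduce degrees is a tool of massively parallel algorithms~\cite{CLMMOS,BHH}. The relation between the matching number and the roots of the matching polynomial in bounded-degree graphs was studied in~\cite{ACFK}. Reweighted subgraph counts from a vertex sample are standard~\cite{KW}, and local statistics of such samples have been used in streaming algorithms for directed cuts~\cite{SSSV}. The logarithmic gain from Chebyshev polynomials is analogous to the gain in support size estimation~\cite{VV,WY}.

\paragraph{Our Results for the Priority Model.} We show that every fixed priority algorithm can be simulated in the ROM model with an arbitrarily small loss in its worst-case ratio (Theorem~\ref{thm:priority}). For fixed orders this answers the question of~\cite{BPS} and lowers the bound $53/54$ to $1-e^{1-e}$. The question remains open for adaptive orders. For the adaptive algorithm \textsc{MinRanking} of~\cite{BPS}, we improve the upper bound from $1/2+1/(2e)$ to $1-1/e$ (Theorem~\ref{thm:minranking}).

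\paragraph{Organization.} Section~\ref{sec:prelim} defines the models and states the classical facts that we use. Section~\ref{sec:stream} presents the streaming algorithm, and Section~\ref{sec:priority} treats priority algorithms. These two sections are independent of each other. Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}
\label{sec:prelim}

All graphs are simple, and logarithms are to base two. We write $\OPT(G)$ for the size of a maximum matching of $G$. For a vertex set $S$, the graph $G[S]$ is the subgraph induced by $S$, and $G-S$ is obtained by deleting $S$.

\subsection{The Streaming Model}

The algorithm knows the vertex set $V=[n]$. The edges arrive once each, in an arbitrary order that does not depend on the random choices of the algorithm. Space is measured in bits. It includes all stored randomness and the working space of the final computation.

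\subsection{The Matching Polytope and the Matching Polynomial}

\begin{theorem}[Edmonds~\cite{Edmonds}]
\label{thm:edmonds}
A nonnegative vector $x$ on the edges is a convex combination of matchings if and only if its sum at each vertex is at most $1$ and its sum inside each set of $2t+1$ vertices is at most $t$.
\end{theorem}

Let $m_k(H)$ be the number of matchings with $k$ edges in a graph $H$. Define the \emph{matching roots} $x_1,\dots,x_{\OPT(H)}$ of $H$ by
\begin{equation}
\label{eq:roots}
\sum_{k\ge0}m_k(H)\lambda^k=\prod_{i=1}^{\OPT(H)}(1+\lambda x_i).
\end{equation}
These are the squares of the positive zeros of the usual matching polynomial.

\begin{theorem}[Heilmann and Lieb~\cite{HL}]
\label{thm:hl}
If $\Delta\ge1$ and $H$ has maximum degree at most $\Delta$, then its matching roots are real and lie in $(0,4\Delta]$.
\end{theorem}

\begin{definition}
A \emph{closed tree-like walk} of length $2j$ in $H$ is a sequence $P_0,\dots,P_{2j}$ of simple paths in $H$ such that $P_0=P_{2j}$ is a single vertex, and each path is obtained from the previous one by appending a vertex or by deleting the last vertex.
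\end{definition}

Such a walk $\omega$ visits a set $V(\omega)$ of at most $j+1$ vertices. It is determined by the last vertices of its paths, and these form an ordinary closed walk in $H$. The closed tree-like walks of $H[S]$ are exactly those of $H$ with $V(\omega)\subseteq S$.

\begin{theorem}[Godsil~\cite{Godsil}]
\label{thm:godsil}
For $j\ge1$, the number of closed tree-like walks of length $2j$ in $H$ is $2\sum_i x_i^j$.
\end{theorem}

\subsection{ROM and Priority Models}

Here $G=(U,V,E)$ is bipartite, with online side $U$. All algorithms are told $V$ and $|U|$. This only makes our negative results stronger. Let $\ROM$ be the supremum of all $\rho$ for which some randomized online algorithm satisfies $\E[\ALG(G)]\ge\rho\OPT(G)$ on every graph when $U$ arrives in uniformly random order. By~\cite{MY,CGPV} we have $0.696\le\ROM\le1-e^{1-e}$.

An \emph{item} consists of the name of an online vertex and the set of names of its neighbors. A \emph{fixed priority algorithm} chooses a total order on all possible items before it sees any of them. It then receives the items of $G$ in this order and decides on each irrevocably. It is \emph{fully randomized} if both the order and the decisions may be random. Its \emph{asymptotic approximation ratio} is the limit, as $t\to\infty$, of the infimum of $\E[\ALG(G)]/\OPT(G)$ over graphs with $\OPT(G)\ge t$.

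\section{Estimating the Matching Size in Sublinear Space}
\label{sec:stream}

This section proves our main theorem.

\begin{theorem}
\label{thm:stream}
For every fixed $\epsilon\in(0,1/2)$ there is a randomized one-pass algorithm that uses $O(n(\log\log n)^3/\log n)$ bits and, for every $n$-vertex graph $G$ and every order of its edges, outputs with probability at least $9/10$ a number $\widehat\mu$ such that
\[
(1/2-\epsilon)\OPT(G)\le\widehat\mu\le\OPT(G).
\]
\end{theorem}

Fix a rational $\eta\in(0,\epsilon/6]$, and set
\[
L=\lceil\log n\rceil,\qquad
s=\Bigl\lfloor\frac{L}{44\log L}\Bigr\rfloor,\qquad
\Delta=\frac{\eta^3s^2}{4},\qquad
r=\frac{2L}{\Delta},\qquad
p=\frac r\eta,\qquad
q=\frac1{L^2}.
\]
Constants in this section may depend on $\eta$, and we assume that $n$ is large in terms of $\eta$. Then
\[
1\le\Delta\le L^2,\qquad p=\Theta\bigl((\log L)^2/L\bigr),\qquad 1/L\le p\le\eta^2/16 .
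\]
We use three independent random vertex sets $Z$, $Y$ and $S$. They contain each vertex independently with probability $p$, $r$ and $q$, respectively. The sets $Z$ and $Y$ serve to reduce the degrees, and $S$ serves to take measurements.

\subsection{Greedy on a Vertex Sample}

Consider the following process. Initially no vertex is marked. A vertex is \emph{active} if it belongs to $Z$ and is unmarked. When an edge $uv$ arrives, $v$ is marked if $u$ was active just before the arrival, and $u$ is marked if $v$ was active just before the arrival. Marks are permanent. Let $W$ be the final set of marked vertices.

The edges that arrive with both endpoints active form a matching $M_Z$, namely the output of \textsc{Greedy} on $G[Z]$. A vertex of $Z$ is first marked exactly when it is matched, so $M_Z$ covers exactly $W\cap Z$. The process also marks vertices outside $Z$. The next lemma says that it marks those that would have been matched had they been sampled.

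\begin{lemma}
\label{lem:indiff}
Let $v$ be a vertex and let $Z_0$ be a set with $v\notin Z_0$. Run the process with $Z=Z_0$ and with $Z=Z_0\cup\{v\}$. Then $v$ is first marked by the same edge in both runs, or by no edge in either run. Until that time, the two runs have the same active vertices apart from $v$.
\end{lemma}

\begin{proof}
We use induction along the stream. Suppose that $v$ is unmarked in both runs and that the active sets agree outside $v$. An edge that does not contain $v$ changes the active set only if both of its endpoints are active, so it has the same effect in both runs. Now consider an edge $uv$. If $u$ is active, then $v$ is marked in both runs. Otherwise $v$ stays unmarked and $u$ stays inactive in both runs.
\end{proof}

\begin{lemma}
\label{lem:paid}
$\E\bigl[\,|W|/2+\OPT(G-W)\bigr]\le(1+2\sqrt p)\OPT(G)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:indiff}, the events $v\in W$ and $v\in Z$ are independent. Put $x_e=\Pr[e\in M_Z]/p$. Since an edge of $M_Z$ has both endpoints in $Z$, we have $x_e\le p$. Moreover,
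\[
\sum_{e\ni v}x_e=\frac{\Pr[v\in W\cap Z]}{p}=\Pr[v\in W].
\]
For each outcome of $Z$ choose a maximum matching of $G-W$, and let $y_e$ be the probability that it contains $e$. Then $y$ is a convex combination of matchings, and $\sum_{e\ni v}y_e\le\Pr[v\notin W]$. Hence $x+y$ has sum at most $1$ at each vertex. Its total is the expectation in the statement.

Consider a set of $2t+1$ vertices, where $t\ge1$. The vertex constraints bound the sum of $x+y$ inside it by $t+1/2$. The sum of $y$ inside it is at most $t$, and the sum of $x$ is at most $pt(2t+1)\le3pt^2$. So the sum of $x+y$ is at most
\[
t\Bigl(1+\min\Bigl\{3pt,\frac1{2t}\Bigr\}\Bigr)\le t(1+2\sqrt p).
\]
By Theorem~\ref{thm:edmonds}, $(x+y)/(1+2\sqrt p)$ is a convex combination of matchings.
\end{proof}

Call an edge \emph{fresh} if both of its endpoints are unmarked just before it arrives. Let $d(v)$ be the number of fresh edges at $v$. Every edge of $G-W$ is fresh.

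\begin{lemma}
\label{lem:fresh}
$\E[d(v)]=\Pr[v\in W]/p$ for every vertex $v$.
\end{lemma}

\begin{proof}
Fix an edge $uv$. We claim that whether it is fresh does not depend on whether $u\in Z$. Apply Lemma~\ref{lem:indiff} to $u$. If $u$ is marked before $uv$ arrives, then this happens in both runs, and $uv$ is fresh in neither. Otherwise the two runs have the same active vertices apart from $u$ until $uv$ arrives. No earlier edge joins $u$ to $v$, so at that time $v$ is marked in both runs or in neither. This proves the claim.

The edge $uv$ is the first to mark $v$ if and only if it is fresh and $u\in Z$. By the claim, this has probability $p\cdot\Pr[uv\text{ is fresh}]$. Now sum over the neighbors $u$ of $v$.
\end{proof}

Lemma~\ref{lem:fresh} controls only the average degree. To control the maximum degree, we \emph{flag} a vertex $v$ whenever a fresh edge $uv$ with $u\in Y$ arrives. Flags have no effect on the marking process. Let $C$ be the set of vertices that are marked or flagged by the end of the stream, and let $H=G-C$.

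\begin{lemma}
\label{lem:reduce}
With probability at least $1-1/n$, the graph $H$ has maximum degree at most $\Delta$. Moreover,
\[
\E\bigl[\,|C|/2+\OPT(H)\bigr]\le(1+2\eta)\OPT(G).
\]
\end{lemma}

\begin{proof}
The set $Z$ determines the fresh edges. Given $Z$, a vertex $v$ remains unflagged with probability $(1-r)^{d(v)}$. If $d(v)>\Delta$, this is at most $e^{-r\Delta}=e^{-2L}\le n^{-2}$. All edges of $H$ are fresh, so a union bound gives the first claim.

By Lemma~\ref{lem:fresh}, the expected number of flagged vertices is at most $r\sum_v\E[d(v)]=\eta\,\E|W|$. Also $\OPT(H)\le\OPT(G-W)$. By Lemma~\ref{lem:paid}, the expectation in the statement is therefore at most $(1+\eta)(1+2\sqrt p)\OPT(G)$. This is at most $(1+2\eta)\OPT(G)$, because $2\sqrt p\le\eta/2$.
\end{proof}

\subsection{Short Walks in Graphs of Small Degree}

By~\eqref{eq:roots}, $\OPT(H)$ is the number of matching roots of $H$. We count these roots approximately, using a polynomial that vanishes at $0$ and is close to $1$ on most of $(0,4\Delta]$. Let $T_s$ be the Chebyshev polynomial of degree $s$, and define
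\[
F(x)=\frac{1-T_s(1-y)}{s^2y},\qquad\text{where } y=\frac{x}{2\Delta}.
\]
Since $T_s(1)=1$, this is a polynomial of degree $s-1$. Substituting $x=4\Delta\sin^2\theta$ gives $1-y=\cos2\theta$, and so $F(x)=\sin^2(s\theta)/(s^2\sin^2\theta)$. Consequently $F(0)=1$ and
\begin{equation}
\label{eq:fejer}
0\le F(x)\le\min\Bigl\{1,\frac{4\Delta}{s^2x}\Bigr\}\qquad\text{for }0<x\le4\Delta.
\end{equation}
Write $1-F(x)=\sum_{j=1}^{s-1}c_jx^j$. Let $a_k$ be the sum of the absolute values of the coefficients of $T_k(1-y)$ as a polynomial in $y$. We have $a_0=1$ and $a_1=2$, and the Chebyshev recurrence gives $a_{k+1}\le4a_k+a_{k-1}$. Hence $a_s\le5^s$, and since $\Delta\ge1$ we get $|c_j|\le5^s$ for all $j$.

Let $\Omega(H)$ be the set of closed tree-like walks in $H$ whose length $2j$ satisfies $1\le j<s$. Give a walk $\omega$ of length $2j$ the weight $c(\omega)=c_j/2$. By Theorem~\ref{thm:godsil},
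\[
\Phi(H):=\sum_{\omega\in\Omega(H)}c(\omega)=\sum_{i=1}^{\OPT(H)}\bigl(1-F(x_i)\bigr).
\]

\begin{lemma}
\label{lem:phi}
If $H$ has maximum degree at most $\Delta$, then $(1/2-2\eta)\OPT(H)\le\Phi(H)\le\OPT(H)$.
\end{lemma}

\begin{proof}
The upper bound follows from Theorem~\ref{thm:hl} and~\eqref{eq:fejer}.

For the lower bound, let $\lambda=1/\eta$, and draw a matching $M$ of $H$ with probability proportional to $\lambda^{|M|}$. Taking the logarithmic derivative of~\eqref{eq:roots} gives
\[
\E|M|=\sum_i f(x_i),\qquad\text{where } f(x)=\frac{\lambda x}{1+\lambda x}.
\]
For an edge $e=uv$, adding $e$ is a bijection from the matchings that cover neither $u$ nor $v$ to the matchings that contain $e$. So the probability that $M$ covers neither endpoint is $\eta\Pr[e\in M]$, and
\[
1\le\Pr[M\text{ covers }u]+\Pr[M\text{ covers }v]+\eta\Pr[e\in M].
\]
Summing over the edges of a maximum matching gives $\OPT(H)\le(2+\eta)\E|M|$.

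Now let $0<x\le4\Delta$. By~\eqref{eq:fejer}, the difference $f(x)-(1-F(x))$ is at most $f(x)\le\lambda x$. It is also at most $F(x)\le4\Delta/(s^2x)$. It is therefore at most the geometric mean of these two bounds, which is $\sqrt{4\Delta\lambda}/s=\eta$. Summing over the $\OPT(H)$ roots, we obtain
\[
\Phi(H)\ge\Bigl(\frac1{2+\eta}-\eta\Bigr)\OPT(H)\ge\Bigl(\frac12-2\eta\Bigr)\OPT(H).\qedhere
\]
\end{proof}

The following estimator depends only on what happens inside the sample $S$:
\begin{equation}
\label{eq:estimator}
X=\frac{|C\cap S|}{2q}+\sum_{\omega\in\Omega(H[S\setminus C])}c(\omega)\,q^{-|V(\omega)|}.
\end{equation}

\begin{lemma}
\label{lem:variance}
Fix $Z$ and $Y$ so that $H$ has maximum degree at most $\Delta$. Then, over the choice of $S$,
\[
\Pr\Bigl[\,\bigl|X-\bigl(|C|/2+\Phi(H)\bigr)\bigr|>n^{5/6}\Bigr]\le n^{-1/3}.
\]
\end{lemma}

\begin{proof}
A walk $\omega\in\Omega(H)$ lies inside $S$ with probability $q^{|V(\omega)|}$. Hence $\E X=|C|/2+\Phi(H)$. The two terms of~\eqref{eq:estimator} are independent, as they depend on disjoint sets of vertices. The first has variance at most $n/q=nL^2$.

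For the second term, let $I_\omega=q^{-|V(\omega)|}\mathbf 1[V(\omega)\subseteq S]$. The covariance of $I_\omega$ and $I_{\omega'}$ is $q^{-|V(\omega)\cap V(\omega')|}-1$. It vanishes for disjoint walks and is always at most $q^{-s}$. At most $2j\Delta^{2j}$ closed walks of length $2j$ pass through a given vertex. So at most $2s^2\Delta^{2s}$ members of $\Omega(H)$ do, and there are at most $4ns^4\Delta^{4s}$ intersecting ordered pairs of walks. The variance of the second term is thus at most
\[
4ns^4\bigl(25\Delta^4/q\bigr)^s\le4ns^4L^{11s}\le4ns^4\,2^{L/4}=n^{5/4+o(1)}.
\]
Here we used $\Delta\le L^2$ and the choice of $s$. Therefore $\Var X\le n^{4/3}$ for large $n$, and Chebyshev's inequality completes the proof.
\end{proof}

\subsection{The Algorithm}

Algorithm~\ref{alg:trial} computes $X$. It records marks only for the vertices of $Z\cup Y\cup S$, and flags only for the vertices of $S$. This is enough, because whether an edge marks one of its endpoints depends only on whether the other endpoint is an unmarked vertex of $Z$.

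\begin{algorithm}[h]
\caption{One trial of the estimator.}
\label{alg:trial}
\begin{algorithmic}
\Procedure{Trial}{}
\State Draw $Z,Y,S$; \Return $\infty$ if any of them exceeds twice its expected size
\ForAll{arriving edges $uv$}
  \If{$u,v\in Z\cup Y\cup S$ and both are unmarked}
    \State If one endpoint is in $Y$ and the other is in $S$, flag the latter (check both ways)
    \State If both endpoints are in $S$, store $uv$
    \State \Return $\infty$ if more than $n/L^2$ edges are stored
  \EndIf
  \State Mark each endpoint in $Z\cup Y\cup S$ whose other endpoint was active before this edge
\EndFor
\State Discard the stored edges that have a marked or flagged endpoint
\State \Return the value $X$ in~\eqref{eq:estimator}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:trial}
\textsc{Trial} uses $O(n(\log L)^3/L)$ bits. It returns $\infty$ with probability $o(1)$, and otherwise it returns $X$.
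\end{lemma}

\begin{proof}
The procedure stores exactly the fresh edges inside $S$. Every edge of $H$ is fresh, so the edges that remain at the end are exactly those of $H[S\setminus C]$. The set $C\cap S$ is known from the marks and flags. Hence $X$ can be evaluated.

By the Chernoff bound, the samples are too large with probability $o(1)$. By Lemma~\ref{lem:fresh}, the expected number of fresh edges in $G$ is at most $n/(2p)\le nL$. Since $S$ is independent of $Z$, the expected number inside $S$ is at most $q^2nL=n/L^3$. By Markov's inequality, the edge limit is exceeded with probability at most $1/L$.

Each sample has at most $2pn$ vertices. We generate it in increasing order and store the gaps between consecutive members in a prefix-free code. By concavity of the logarithm, this takes $O(pn\log(1/p))=O(n(\log L)^3/L)$ bits. Marks and flags take $O(pn)$ bits, and the stored edges take $O(n/L)$ bits. Finally, the walks in~\eqref{eq:estimator} can be enumerated by depth-first search, and their weights added exactly, with $\mathrm{polylog}(n)$ further bits.
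\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
In a single pass we run $R=\lceil3/\eta\rceil$ independent trials. Alongside them we run \textsc{Greedy}, storing its matching explicitly and abandoning it as soon as it has more than $n/L^2$ edges. If \textsc{Greedy} finishes, we output the size of its matching, which lies between $\OPT(G)/2$ and $\OPT(G)$. Otherwise we output the smallest value returned by a trial, divided by $1+5\eta$. \textsc{Greedy} uses $O(n/L)$ bits, so the space bound follows from Lemma~\ref{lem:trial}.

Suppose that \textsc{Greedy} is abandoned. Then $\OPT(G)>n/L^2$, and so $n^{5/6}\le\eta\OPT(G)$. By Lemmas~\ref{lem:reduce}, \ref{lem:variance} and~\ref{lem:trial}, with probability $1-o(1)$ every trial has a graph $H$ of maximum degree at most $\Delta$ and returns a value within $\eta\OPT(G)$ of $|C|/2+\Phi(H)$. Assume that this happens.

Deleting a vertex lowers the maximum matching size by at most one, so $\OPT(G)\le|C|+\OPT(H)$. By Lemma~\ref{lem:phi}, every trial therefore returns at least
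\[
(1/2-2\eta)\bigl(|C|+\OPT(H)\bigr)-\eta\OPT(G)\ge(1/2-3\eta)\OPT(G).
\]

In the other direction, Lemma~\ref{lem:reduce} and Markov's inequality show that each trial satisfies $|C|/2+\OPT(H)\le(1+4\eta)\OPT(G)$ with probability at least $1-\frac{1+2\eta}{1+4\eta}\ge\eta$. So at least one trial satisfies it, except with probability $(1-\eta)^R\le e^{-3}$. Since $\Phi(H)\le\OPT(H)$, that trial returns at most $(1+5\eta)\OPT(G)$.

Thus, with probability at least $1-e^{-3}-o(1)\ge9/10$, the output is at most $\OPT(G)$ and at least $\frac{1/2-3\eta}{1+5\eta}\OPT(G)\ge(1/2-6\eta)\OPT(G)$.
\end{proof}

\section{Sorting versus Shuffling in the Priority Model}
\label{sec:priority}

We now turn to the order of the input in bipartite matching.

\begin{theorem}
\label{thm:priority}
\leavevmode
\begin{enumerate}
\item[(a)] The supremum of the asymptotic approximation ratios of fully randomized fixed priority algorithms is $\ROM$. In particular, it is at most $1-e^{1-e}$.
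\item[(b)] For fixed priority algorithms with a deterministic order and randomized decisions, the best asymptotic approximation ratio is $1-1/e$.
\end{enumerate}
\end{theorem}

The positive halves are immediate. For (a), order the items by independent uniform keys attached to the online names, and run a ROM algorithm. For (b), run \textsc{Ranking} in any fixed order. For the negative halves, we pad each neighborhood with many vertices from a small pool of \emph{hubs}. Hubs add little to any matching, but an order chosen in advance cannot tell them from real neighbors. The use of a few high-degree vertices to disguise degrees appears in the construction of Besser and Poloczek~\cite{BP}. We show that random padding defeats every fixed order.

\subsection{The Padded Graph}

Let $\mathcal D$ be a distribution on bipartite graphs with $n$ online vertices, $k$ offline vertices and at least one edge. We use integer parameters $B$, $d\ge2k$, $m$ and $N\ge4B$. They will be chosen large, in this order.

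Take disjoint independent samples $G_1,\dots,G_m$ from $\mathcal D$, which we call \emph{copies}, and add $h=d^3$ offline hubs. An online vertex with $a$ neighbors in its copy draws $d-a$ hubs independently and uniformly, with repetitions allowed, and is joined to them. Every vertex receives an independent uniform name from $[N]$. The instance is \emph{valid} if no two vertices on the same side have the same name. The offline side is declared to be $[N]$, and unused names are isolated vertices.

Fix a total order on the items with names in $[N]$. Let $\nu$ be the distribution of the item $(z_0,\{z_1,\dots,z_d\})$, where $z_0,\dots,z_d$ are independent and uniform in $[N]$. No item has probability above $1/N$ under $\nu$. So we can cut the order into $B$ consecutive intervals, called \emph{buckets}, whose probabilities $\pi_1,\dots,\pi_B$ under $\nu$ lie in $[1/(2B),2/B]$.

Let $\xi$ denote the names of all offline vertices, including the hubs. Fix a copy and a set $A$ of its offline vertices. Let $\varphi_A(\beta)$ be the probability, given $\xi$, that an online vertex whose neighborhood in that copy is $A$ gets an item in bucket $\beta$. Given $\xi$ and the copies, the items of different online vertices are independent.

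\begin{lemma}
\label{lem:padding}
For every $A$ and $\beta$ we have $\E_\xi\bigl[(\varphi_A(\beta)-\pi_\beta)^2\bigr]\le6k/d$.
\end{lemma}

\begin{proof}
Let $a=|A|$, and let $g(z_0,\dots,z_d)$ be the indicator that $(z_0,\{z_1,\dots,z_d\})$ lies in bucket $\beta$. Put $\psi=\E[g\mid z_1,\dots,z_a]$, so that $\E\psi=\pi_\beta$. If $a=0$, then $\Var\psi=0$. Otherwise $z_1,\dots,z_d$ contain $\lfloor d/a\rfloor\ge d/(2k)$ disjoint blocks of size $a$. The conditional expectations of $g-\pi_\beta$ given these blocks are mutually orthogonal projections of $g-\pi_\beta$. By symmetry, each has variance $\Var\psi$. Their variances sum to at most $\Var g\le1$, so $\Var\psi\le2k/d$.

If an online vertex draws distinct hubs, then its item has distribution $\nu$ when we average over $\xi$. Hence $|\E\varphi_A(\beta)-\pi_\beta|\le d^2/(2h)$.

Next, $\E[\varphi_A(\beta)^2]$ is the probability that two online vertices with the same set $A$ and independent draws both fall in bucket $\beta$. Except with probability $2d^2/h$, all of their hub draws are distinct. In that case the two items share the names of $A$, and all their other names are independent. Hence $\E[\varphi_A(\beta)^2]\le\E[\psi^2]+2d^2/h$. Combining these bounds gives
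\[
\E\bigl[(\varphi_A(\beta)-\pi_\beta)^2\bigr]\le\Var\psi+3d^2/h\le6k/d.\qedhere
\]
\end{proof}

\subsection{Negative Result}

\begin{proof}[Proof of Theorem~\ref{thm:priority}(a)]
Let $\rho>\ROM$. For some $n$ and $k$, no randomized ROM algorithm achieves ratio $\rho$ on all graphs of that size. By the minimax theorem, there is a distribution $\mathcal D$ as above on which every ROM algorithm has expected matching size at most $\rho\bar\mu$, where $\bar\mu=\E_{\mathcal D}[\OPT]\ge1$.

Fix the coins of the priority algorithm, and hence its order. The distribution of the padded graph does not depend on these coins. Fix a copy $c$. Let $Y_c$ be the number of edges of $G_c$ in the output, or $0$ if the instance is invalid. We compare the real experiment with an \emph{ideal} one, which differs only in the items of copy $c$. In the ideal experiment, each online vertex of $G_c$ first draws a bucket $\beta$ independently from $\pi$. It then draws its item from the real distribution conditioned on $\xi$, on its neighborhood $A$, and on the bucket $\beta$. If $\varphi_A(\beta)=0$, the instance is declared invalid. Since $G_c$ is independent of $\xi$, Lemma~\ref{lem:padding} shows that the two experiments can be coupled to agree except with probability $nB\sqrt{6k/d}$.

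A ROM algorithm whose input is $G_c$ can simulate the ideal experiment. It draws $\xi$, all other copies with their items, and $n$ independent buckets from $\pi$, which it sorts as $\beta_1\le\dots\le\beta_n$. When the $i$th vertex arrives, it draws an item for this vertex conditioned on the bucket $\beta_i$. It passes to the priority algorithm all remaining items of other copies that precede this item, followed by the item itself. If the priority algorithm matches the vertex inside $G_c$, the ROM algorithm makes the same match. It stops if two of its buckets coincide or if the instance turns out to be invalid.

Assigning sorted buckets along a uniformly random arrival order is the same as assigning independent buckets to the vertices. So the simulation has the ideal distribution. When the buckets are distinct, the items are passed in priority order. Two buckets coincide with probability at most $n^2/B$. Since $Y_c\le n$, in the real experiment we get
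\[
\E[Y_c]\le\rho\bar\mu+n^3/B+n^2B\sqrt{6k/d}.
\]

Given $\delta>0$, choose $B$ and then $d$ so that each of the last two terms is at most $\delta$. Then choose $m\ge h/\delta$, and choose $N$ so that the instance is invalid with probability at most $\delta/n$. At most $h$ matched edges use hubs. Averaging over the coins of the algorithm, we obtain
\[
\E[\ALG\cdot\mathbf 1_{\rm valid}]\le m(\rho\bar\mu+3\delta),
\qquad
\E[\OPT\cdot\mathbf 1_{\rm valid}]\ge m(\bar\mu-\delta).
\]
So on some valid instance the algorithm has ratio at most $(\rho+3\delta)/(1-\delta)$. That instance has $\OPT\ge m$, and $m$ can be arbitrarily large. Now let $\delta\to0$ and $\rho\to\ROM$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:priority}(b)]
Karp, Vazirani and Vazirani~\cite{KVV} give a distribution $\mathcal D$ on graphs with $n$ vertices per side and a perfect matching, on which every online algorithm has expected matching size at most $(1-1/e+o(1))n$ when the vertices arrive in the order $1,\dots,n$. We take $k=B=n$.

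The priority order is now known to the adversary, who changes the construction as follows. The $i$th online vertex of each copy draws its item conditioned on bucket $i$, unless $\varphi_A(i)<1/(4B)$. In that case we call the vertex \emph{exceptional}, and it draws its item without conditioning. Since $\pi_i\ge1/(2B)$, Lemma~\ref{lem:padding} and Markov's inequality show that a vertex is exceptional with probability at most $96kB^2/d$. Given everything else, each online name takes any particular value with probability at most $4B/N$. So the instance is still valid with probability tending to $1$ as $N\to\infty$.

A copy without exceptional vertices is processed in the order $1,\dots,n$. An online algorithm can simulate this as in part (a), stopping if it meets an exceptional vertex. Therefore
\[
\E[Y_c]\le(1-1/e+o(1))n+96kB^2n^2/d .
\]
We conclude as in part (a), letting $N$, $m$, $d$ and finally $n$ tend to infinity.
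\end{proof}

\subsection{The \textsc{MinRanking} Algorithm}

The adaptive algorithm \textsc{MinRanking}~\cite{BPS} draws a uniformly random ranking of the offline vertices. It repeatedly picks an unprocessed online vertex with the fewest available neighbors and matches it to its best-ranked available neighbor, if there is one. Theorem~\ref{thm:priority} does not cover this algorithm, but a simpler padding does.

\begin{theorem}
\label{thm:minranking}
The asymptotic approximation ratio of \textsc{MinRanking} is at most $1-1/e$.
\end{theorem}

\begin{proof}
Take $m$ copies of the graph with edges $u_iv_j$ for $1\le i\le j\le k$. On one copy, with arrival order $u_1,\dots,u_k$, \textsc{Ranking} has expected matching size $R_k=(1-1/e+o(1))k$~\cite{KVV}. Let block $i$ consist of the $m$ copies of $u_i$. Join all vertices of block $i$ to a set of $i(k+1)$ hubs that belongs to this block alone. There are at most $2k^3$ hubs in total.

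A vertex of block $i$ has at most $i(k+1)+k$ available neighbors. A vertex of a later block, none of whose members has been processed, has at least $(i+1)(k+1)$. So the blocks are processed in order. A copy in which no vertex is matched to a hub receives exactly the matching of \textsc{Ranking}, and there are at most $2k^3$ other copies. The expected size of the output is thus at most $mR_k+2k^4$, while $\OPT=mk$. Let $m\to\infty$ and then $k\to\infty$.
\end{proof}

\begin{remark}
A lower bound of $1-1/e$ for \textsc{MinRanking} is stated in~\cite{BPS}, and together with Theorem~\ref{thm:minranking} it would give the exact ratio. That bound is inferred from the guarantee for \textsc{Ranking}, which assumes that the arrival order is independent of the ranks. The order used by \textsc{MinRanking} depends on the ranks, so we claim only the upper bound.
\end{remark}

\section{Conclusion and Open Problems}
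\label{sec:conclusion}

We have seen that linear memory is not needed to estimate the matching size with essentially the ratio of \textsc{Greedy}. We have also seen that sorting the input in advance is no better, in the worst case, than shuffling it. Several questions remain.

\begin{openproblem}
What is the exact one-pass space complexity of estimating the maximum matching size within a constant factor? Our method saves only a logarithmic factor, because the variance in Lemma~\ref{lem:variance} is exponential in the length of the walks.
\end{openproblem}

\begin{openproblem}
When the online vertices of a bipartite graph arrive with their neighborhoods, can the size be estimated with ratio $1-1/e-\epsilon$ in one pass and $o(n)$ bits?
\end{openproblem}

\begin{openproblem}
Is there an adaptive priority algorithm whose ratio exceeds $\ROM$? Such an algorithm can identify the hubs after seeing a few items, so the padding of Section~\ref{sec:priority} does not apply to it.
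\end{openproblem}

\begin{thebibliography}{99}
\small

\bibitem{ACFK} M.~Ab\'ert, P.~Csikv\'ari, P.~Frenkel and G.~Kun. Matchings in Benjamini--Schramm convergent graph sequences. \emph{Trans. Amer. Math. Soc.}, 368, 2016.

\bibitem{AJX} S.~Assadi, M.~Jiang and M.~Xiang. Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.

\bibitem{AKL} S.~Assadi, S.~Khanna and Y.~Li. On estimating maximum matching size in graph streams. In \emph{SODA}, 2017.

\bibitem{ALT} S.~Assadi, S.~C. Liu and R.~E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. In \emph{SOSA}, 2021.

\bibitem{BHH} S.~Behnezhad, M.~Hajiaghayi and D.~G. Harris. Exponentially faster massively parallel maximal matching. In \emph{FOCS}, 2019.

\bibitem{BP} B.~Besser and M.~Poloczek. Greedy matching: Guarantees and limitations. \emph{Algorithmica}, 77, 2017.

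\bibitem{BNR} A.~Borodin, M.~N. Nielsen and C.~Rackoff. (Incremental) priority algorithms. \emph{Algorithmica}, 37, 2003.

\bibitem{BPS} A.~Borodin, D.~Pankratov and A.~Salehi-Abari. On conceptually simple algorithms for variants of online bipartite matching. arXiv:1706.09966, 2017.

\bibitem{CK} A.~Chakrabarti and S.~Kale. Strong fooling sets for multi-player communication with applications to deterministic estimation of stream statistics. In \emph{FOCS}, 2016.

\bibitem{CGPV} F.~Chierichetti, M.~Giacchini, A.~Panconesi and A.~Vattani. A new impossibility result for online bipartite matching problems. In \emph{ICALP}, 2025.

\bibitem{CLMMOS} A.~Czumaj, J.~{\L}\k{a}cki, A.~M\k{a}dry, S.~Mitrovi\'c, K.~Onak and P.~Sankowski. Round compression for parallel matching algorithms. In \emph{STOC}, 2018.

\bibitem{DFM} P.~D\"utting, M.~Feldman and M.~Molina. Optimal online stochastic matching. arXiv:2610.19866, 2026.

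\bibitem{Edmonds} J.~Edmonds. Maximum matching and a polyhedron with 0,1-vertices. \emph{J. Res. Nat. Bur. Standards}, 69B, 1965.

\bibitem{EHLMO} H.~Esfandiari, M.~Hajiaghayi, V.~Liaghat, M.~Monemizadeh and K.~Onak. Streaming algorithms for estimating the matching size in planar graphs and beyond. In \emph{SODA}, 2015.

\bibitem{FKMSZ} J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri and J.~Zhang. On graph problems in a semi-streaming model. \emph{Theoret. Comput. Sci.}, 348, 2005.

\bibitem{Godsil} C.~D. Godsil. Matchings and walks in graphs. \emph{J. Graph Theory}, 5, 1981.

\bibitem{HL} O.~J. Heilmann and E.~H. Lieb. Theory of monomer-dimer systems. \emph{Comm. Math. Phys.}, 25, 1972.

\bibitem{KKS} M.~Kapralov, S.~Khanna and M.~Sudan. Approximating matching size from random streams. In \emph{SODA}, 2014.

\bibitem{KMNT} M.~Kapralov, S.~Mitrovi\'c, A.~Norouzi-Fard and J.~Tardos. Space efficient approximation to maximum matching size from uniform edge samples. In \emph{SODA}, 2020.

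\bibitem{KMT} C.~Karande, A.~Mehta and P.~Tripathi. Online bipartite matching with unknown distributions. In \emph{STOC}, 2011.

\bibitem{KVV} R.~M. Karp, U.~V. Vazirani and V.~V. Vazirani. An optimal algorithm for on-line bipartite matching. In \emph{STOC}, 1990.

\bibitem{KW} J.~M. Klusowski and Y.~Wu. Counting motifs with graph sampling. In \emph{COLT}, 2018.

\bibitem{MY} M.~Mahdian and Q.~Yan. Online bipartite matching with random arrivals: An approach based on strongly factor-revealing LPs. In \emph{STOC}, 2011.

\bibitem{MV} A.~McGregor and S.~Vorotnikova. A simple, space-efficient, streaming algorithm for matchings in low arboricity graphs. In \emph{SOSA}, 2018.

\bibitem{PB} N.~Pena and A.~Borodin. On the limitations of deterministic de-randomizations for online bipartite matching and max-sat. arXiv:1608.03182, 2016.

\bibitem{SSSV} R.~R. Saxena, N.~G. Singer, M.~Sudan and S.~Velusamy. Streaming algorithms via local algorithms for maximum directed cut. In \emph{SODA}, 2025.

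\bibitem{Terao} T.~Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718, 2026.

\bibitem{VV} G.~Valiant and P.~Valiant. Estimating the unseen: An $n/\log(n)$-sample estimator for entropy and support size, shown optimal via new CLTs. In \emph{STOC}, 2011.

\bibitem{WY} Y.~Wu and P.~Yang. Chebyshev polynomials, moment matching, and optimal estimation of the unseen. \emph{Ann. Statist.}, 47, 2019.

\end{thebibliography}

\end{document}
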